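# The Calderón problem on cubic grids: singly exponential stability and polynomial-time reconstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alessandrini and Vessella proved that a conductivity which is constant on each of $N$ known cells depends Lipschitz continuously on its local Dirichlet-to-Neumann map. Their proof bounds the Lipschitz constant by iterated exponentials, while Rondi's lower bound is a single exponential. We show that on cubic grids the growth is singly exponential. The constant is at most $\exp(CN^{2+2/d}\log N)$ in every dimension $d\ge2$, for arbitrary contrast and data on an arbitrary boundary patch. We also show that one semidefinite program recovers the conductivity to accuracy $\varepsilon$ in time polynomial in $N$ and $\log(1/\varepsilon)$.

## 1. Introduction

### Setting

Fix $d\ge2$ and $0<a<b$. Let $\Omega\subset\mathbb R^d$ be a connected Lipschitz domain whose closure is a finite union of unit lattice cubes. Let $\Sigma\subset\partial\Omega$ be nonempty and relatively open.

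For $h=1/n$, the grid $h\mathbb Z^d$ cuts $\Omega$ into $N=|\Omega|n^d$ open cubes, called *cells*. Let $\mathcal C_n$ be the set of conductivities $\sigma$ with a constant value $\sigma_Q\in[a,b]$ on each cell $Q$. Put
$$\mathcal B_\sigma(u,v)=\int_\Omega\sigma\nabla u\cdot\nabla v,\qquad X=\{u\in H^1(\Omega):u=0\text{ on }\partial\Omega\setminus\Sigma\}.$$
We call $u$ a *solution* if $\mathcal B_\sigma(u,v)=0$ for all $v\in H_0^1(\Omega)$. The local Dirichlet-to-Neumann map is the symmetric bilinear form on $X$ given by
$$\Lambda_\sigma(u,u)=\min\{\mathcal B_\sigma(v,v):v-u\in H^1_0(\Omega)\}.\tag{1}$$
It depends only on traces, and we take its norm with respect to $H^1(\Omega)$. Let $L_N$ be the least constant such that
$$\|\sigma-\sigma'\|_\infty\le L_N\|\Lambda_\sigma-\Lambda_{\sigma'}\|\qquad(\sigma,\sigma'\in\mathcal C_n).$$

### Previous results

Alessandrini and Vessella [2] proved Lipschitz stability for piecewise constant conductivities. They iterate a logarithmic estimate along a chain of cells, which gives a tower of exponentials of growing height. Rüland and Sincich [17] state such a bound explicitly for the Schrödinger analogue. Rondi [15] proved the lower bound $\exp(cN^{1/(2d-1)})$ on cubic grids. This left open whether a single exponential is also an upper bound.

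Singly exponential upper bounds are known for the fractional Calderón problem [16] and for the Helmholtz equation with full data [3]. The proof in [3] uses complex geometrical optics solutions for bounded potentials. These are unavailable for discontinuous conductivities when $d\ge3$. Indeed, a recent preprint [14] reports nonuniqueness for bounded measurable conductivities in three dimensions. Sharp results for the problem linearized at a constant conductivity appear in [6, 18]. For the nonlinear conductivity problem I know of no earlier bound $L_N\le\exp(N^C)$, even with full data.

Harrach [11] showed that the problem with finitely many unknowns is equivalent to a convex program. His compactness argument gives no bound on the cost vector, the number of measurements or the stability constant; see also [1]. His recent globally convergent solver [12] includes a global search. I know of no earlier polynomial-time guarantee.

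### New results

Write $T=N^{2+2/d}\log N$. Constants in the theorems depend only on $\Omega,\Sigma,a,b$.

**Theorem 1.** For all large $n$,
$$\exp(cN^{1/d})\le L_N\le\exp(CN^{2+2/d}\log N).$$

The upper bound is the main result. The lower bound also follows from [18], and we include a short proof. Together they give $\log\log L_N\asymp\log N$. We do not determine the optimal power of $N$, and we do not treat general meshes.

**Theorem 2.** Fix $\Omega$, $\Sigma$ and rational $a,b$. There is a deterministic algorithm that, given $n$ and $\varepsilon\in(0,1/2)$, does the following for every $\hat\sigma\in\mathcal C_n$.

1. It selects $m$ piecewise polynomial voltages supported in $\Sigma$, independently of $\hat\sigma$.
2. It reads the $m\times m$ matrix of $\Lambda_{\hat\sigma}$ on these voltages, with entrywise error at most $2^{-k}$.
3. It solves one linear semidefinite program and returns $\sigma$ with $\|\sigma-\hat\sigma\|_\infty\le\varepsilon$.

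The numbers $m$ and $k$, and the number of bit operations, are bounded by a polynomial in $N+\log(1/\varepsilon)$.

Both theorems follow from the next one. Write $E_Q(u)=\int_Q|\nabla u|^2$.

**Theorem 3.** For all large $n$ there are weights $w_Q\in[e^{-CT},1]$ with the following property. For every $\sigma\in\mathcal C_n$ and every cell $P$, there is a solution $u\in X$ with
$$w_PE_P(u)=1,\qquad\sum_{Q\ne P}w_QE_Q(u)\le\frac1{2N},\qquad\|u\|_{H^1}\le e^{CT}.\tag{2}$$

### Method and credit

The key idea is Harrach's [11]. One grades the cells by weights, independent of $\sigma$, so that each cell dominates all the others for some localized potential [7]. Convexity in the Loewner order then removes the nonlinearity.

Harrach chooses the weights one cell at a time. We read them all off one global Carleman weight. Carleman estimates are known across smooth interfaces [13], so the difficulty lies at the edges and corners of the grid. We avoid unique continuation there. At frequency $\lambda$, the edges and corners impose only $O(n^2\lambda^{d-2}\log\lambda)$ linear conditions. A cube of side $\rho$ carries about $\rho^d\lambda^{d-1}$ independent approximate solutions. The second number exceeds the first for some $\lambda$ polynomial in $n$, and this produces an exact solution.

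The count is in the spirit of Demailly's holomorphic Morse inequalities [4]. We also use Hörmander's duality method, weights of Fursikov–Imanuvilov type [5], and geometric $hp$-meshes [10].

## 2. A Carleman estimate up to finite codimension

It suffices to prove Theorem 3 for a smaller patch. In Sections 2–4 we therefore assume that $\Sigma$ is an open disc compactly contained in the relative interior of a boundary facet. Here boundary facets are the closed faces of unit cubes that make up $\partial\Omega$. Let $\Sigma_0$ be the concentric closed disc of half the radius.

Call $\psi\in C^2(\mathbb R^d)$ *$M$-admissible* if:

- $|\psi|,|\nabla\psi|,|D^2\psi|\le M$;
- $|\nabla\psi|\ge1/M$ on $\overline\Omega$;
- $\nu_F\cdot\nabla\psi\le0$ on $F\setminus\Sigma_0$ for each boundary facet $F$ with outer normal $\nu_F$.

Sections 2 and 3 prove the following.

**Proposition 4.** For each $M$ there are $\beta$ and $C_*$ with the following property. Let $\psi$ be $M$-admissible, let $\sigma\in\mathcal C_n$, and let $G$ be a cube of side $\rho$ inside a cell. Suppose that $\lambda\ge3$ and $\lambda/\log\lambda\ge C_*n^2\rho^{-d}$. Put $\Phi=\lambda e^{\beta\psi}$. Then some nonzero solution $u\in X$ satisfies
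$$\int_\Omega e^{-2\Phi}(|\nabla u|^2+u^2)\le C_*\int_Ge^{-2\Phi}|\nabla u|^2.\tag{3}$$

### 2.1 Parameters and norms

We choose a large constant $A$ first, and then $\beta$ and $K$ depending on $A$. In Sections 2 and 3:

- $c,C$ depend only on $d,a,b,M$, and not on $A,\beta,K$;
- $c_*,C_*$ may also depend on $A,\beta,K,\Omega,\Sigma$.

The hypothesis of Proposition 4 lets us assume $\lambda\ge C_*n^4$, with $C_*$ as large as needed. Write $\mathcal B=\mathcal B_\sigma$, and define the functions
$$\tau=|\nabla\Phi|,\qquad\kappa=\beta|\nabla\psi|\,\tau,\qquad\ell=A\kappa^{-1/2}.$$
On $\overline\Omega$, both $\tau$ and $\kappa$ lie between $c_*\lambda$ and $C_*\lambda$. Their Lipschitz constants are at most $C_*\lambda$. Hence we may assume that $K/\tau<\ell<h/100$ on $\overline\Omega$, and that $\tau$ and $\kappa$ vary by at most a factor $2$ on each ball $B(z,10d\ell(z))$, $z\in\overline\Omega$.

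At $z\in\overline\Omega$, use orthonormal coordinates $(t,x')$ centred at $z$, with the $t$-axis along $\nabla\psi(z)$. Taylor's formula gives, for $|x-z|\le1$,
$$\big|\Phi(x)-\Phi(z)-\tau(z)t-\tfrac12\kappa(z)t^2\big|\le M^3\beta^{-1}\kappa(z)|x-z|^2+C_*\lambda|x-z|^3.$$
Fix an integer $\beta\ge8d^2M^3A^2$. For large $\lambda$ we obtain
$$\big|\Phi(x)-\Phi(z)-\tau(z)t-\tfrac12\kappa(z)t^2\big|\le1\quad\text{on }B(z,2d\ell(z)).\tag{4}$$

Define
$$\|v\|_+^2=\int_\Omega e^{2\Phi}(|\nabla v|^2+\tau^2v^2),\qquad\|u\|_-^2=\int_\Omega e^{-2\Phi}\frac{\kappa}{\tau^2}(|\nabla u|^2+\tau^2u^2).$$
A further subscript restricts the domain of integration. If $\chi$ is Lipschitz and supported in a set $E$, then
$$|\mathcal B(\chi v,u)-\mathcal B(v,\chi u)|=\Big|\int\sigma(v\nabla u-u\nabla v)\cdot\nabla\chi\Big|\le b\sup\frac{|\nabla\chi|}{\sqrt\kappa}\,\|v\|_{+,E}\|u\|_{-,E}.\tag{5}$$

### 2.2 Two estimates for the Laplacian

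In this subsection $\tau$ and $\kappa$ are constants, and $B=B(0,R)$. For a function $W(t)$ put
$$|v|_W^2=\int_Be^{2W}(|\nabla v|^2+\tau^2v^2),\qquad S_W(v)=\sup_{u\in H^1(B),\ |u|_{-W}\le1}\int_B\nabla v\cdot\nabla u.$$

**Lemma 5.**

(a) Let $W=\tau t+\kappa t^2/2$, with $0<\kappa\le\tau^2$ and $\kappa R\le\tau/2$. Then $|v|_W\le C\tau\kappa^{-1/2}S_W(v)$ for all $v\in H_0^1(B)$.

(b) Let $W=\tau t$ and $1\le K\le\tau R$. Then $|v|_W\le C(\tau R/K)S_W(v)$ on a closed subspace of $H_0^1(B)$ of codimension at most $CK^2(\tau R)^{d-2}$.

*Proof.* Let $(\omega,\xi)$ be the Fourier variables dual to $(t,x')$, and let $|\nabla'|$ be the multiplier $|\xi|$. Write $\|\cdot\|$ for the $L^2$ norm, and $\|\cdot\|_{\pm1}$ for the norms with multipliers $(\omega^2+|\xi|^2+\tau^2)^{\pm1/2}$.

Put $f=e^Wv$, extended by zero, and $q=(\partial_t-W'+|\nabla'|)f$. Then
$$e^W\Delta v=(\partial_t-W'-|\nabla'|)q.$$
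Since $|W'|\le2\tau$ on $B$, we have $|v|_W\le C\|f\|_1$ and, by duality, $\|e^W\Delta v\|_{-1}\le CS_W(v)$. Comparing symbols gives
$$\|(\partial_t-\tau-|\nabla'|)q\|_{-1}\ge\|q\|.$$

(a) The function $q$ is supported in $|t|\le R$, so $\|\kappa tq\|_{-1}\le\|q\|/2$. Hence $\|q\|\le CS_W(v)$. Integration by parts in $t$ gives
$$\|q\|^2=\|\partial_tf\|^2+\|(|\nabla'|-W')f\|^2+\kappa\|f\|^2.$$
Therefore $\|f\|_1\le C(\|q\|+\tau\|f\|)\le C\tau\kappa^{-1/2}\|q\|$.

(b) Make the same definitions on the torus of side $4R$. Again $\|q\|\le CS_W(v)$. The symbol of $f\mapsto q$ has modulus
$$g=\big(\omega^2+(|\xi|-\tau)^2\big)^{1/2},$$
which is the distance to a $(d-2)$-sphere of radius $\tau$. By volume comparison, at most $CK^2(\tau R)^{d-2}$ lattice frequencies have $g<K/R$. Require the corresponding Fourier coefficients of $f$ to vanish. At every other frequency,
$$(\omega^2+|\xi|^2+\tau^2)^{1/2}\le g+2\tau\le3(\tau R/K)g.$$
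Thus $\|f\|_1\le3(\tau R/K)\|q\|$. ∎

### 2.3 Local estimates on the grid

Let $D(x)$ be the distance from $x$ to the codimension-two skeleton of the grid, that is, to the set of points with at least two coordinates in $h\mathbb Z$. On $\overline\Omega$ define
$$r=\min\big\{\ell,\ \max\{D/10,\ K/\tau\}\big\}.$$
Then $K/\tau\le r\le\ell$, and $r$ is $\frac1{10}$-Lipschitz for large $\lambda$.

**Lemma 6.** If $K$ is large enough in terms of $A$, the following holds. Let $z\in\overline\Omega$, $r=r(z)$ and $O=\Omega\cap B(z,r)$. There is a closed subspace $V_z\subset H_0^1(O)$ such that each $v\in V_z$ admits $u\in H^1(O)$, vanishing on $B(z,r)\cap(\partial\Omega\setminus\Sigma)$, with
$$\mathcal B(v,u)=\|v\|_+^2,\qquad\|u\|_{-,O}\le C\frac r{\ell(z)}\|v\|_+.\tag{6}$$
The codimension of $V_z$ is zero if $r=\ell(z)$, and at most $C_*(\lambda r)^{d-2}$ otherwise.

*Proof.* **Case 1: $r=K/\tau(z)$.** Put $f=e^\Phi v$, extended by zero. Require $f$ to have mean zero on every cube of a lattice of side $c/\tau(z)$. This imposes at most $CK^d\le C_*(\lambda r)^{d-2}$ conditions.

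For small $c$, Poincaré's inequality gives $b\int\tau^2f^2\le\frac a2\int|\nabla f|^2$. So $u_0=e^\Phi f$ satisfies
$$\mathcal B(v,u_0)=\int\sigma(|\nabla f|^2-\tau^2f^2)\ge c\|v\|_+^2,$$
$$\|u_0\|_-\le C\frac{\sqrt{\kappa(z)}}{\tau(z)}\|v\|_+=C\frac AK\frac r{\ell(z)}\|v\|_+.$$
If $K\ge A$, a multiple of $u_0$ satisfies (6).

**Case 2: $r>K/\tau(z)$.** Then $D(z)\ge10r$, so $B(z,3r)$ meets at most one grid hyperplane. If $B(z,r)$ meets none, put $z'=z$ and $B=B(z,r)$. Otherwise let $z'\in\overline\Omega$ be the projection of $z$ onto that hyperplane $\Pi$, and put $B=B(z',2r)$.

Freeze $\tau$ and $\kappa$ at $z'$, and use the coordinates at $z'$. Set
$$W=\tau t+\kappa t^2/2\quad\text{if }r=\ell(z),\qquad W=\tau t\quad\text{if }r<\ell(z).$$
The hypotheses of Lemma 5(a) or 5(b), respectively, hold for large $\lambda$. Extend $v$ by zero to $B$.

If there is no hyperplane, $\sigma$ is constant on $B$ and Lemma 5 applies directly. Otherwise we reduce to Lemma 5 by reflection. Let $*$ denote reflection in $\Pi$. Label the two half-balls $B_\pm$ so that $\nabla\psi(z')$ points into $B_+$ or along $\Pi$. Since $W$ increases with $t$ on $B$,
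$$W(x)\ge W(x^*)\qquad(x\in B_+).\tag{7}$$
Let $\sigma_\pm$ be the conductivities on the halves contained in $\Omega$. Choose a number $\mu$ as follows.

- If both halves lie in $\Omega$, take $\mu=(\sigma_+-\sigma_-)/(\sigma_++\sigma_-)$.
- If $z'\in\partial\Omega\setminus\Sigma_0$, admissibility lets us take $B_+=B\cap\Omega$. Take $\mu=-1$.
- If $z'\in\Sigma_0$, relabel so that $B_+=B\cap\Omega$, and take $\mu=0$. In this case (7) is not needed, and $B\cap\partial\Omega\subset\Sigma$.

Given $\tilde u\in H^1(B)$, define
$$\tilde v=\begin{cases}v&\text{on }B_+,\\(1-\mu)v+\mu v^*&\text{on }B_-,\end{cases}\qquad u=\begin{cases}(\tilde u+\mu\tilde u^*)/\sigma_+&\text{on }B_+,\\(1-\mu)\tilde u/\sigma_-&\text{on }B_-\cap\Omega.\end{cases}$$
Then $\tilde v\in H^1_0(B)$. In the interior case the traces of $u$ on $\Pi$ agree, because $(1+\mu)/\sigma_+=(1-\mu)/\sigma_-$. When $\mu=-1$, $u$ vanishes on $\Pi$. In all cases a change of variables gives
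$$\int_B\nabla\tilde v\cdot\nabla\tilde u=\mathcal B(v,u).$$

On $B_-$ we have $v=(\tilde v-\mu\tilde v^*)/(1-\mu)$, and $1-\mu\ge a/b$. Hence (7) yields
$$|v|_W\le C|\tilde v|_W,\qquad|u|_{-W}\le C|\tilde u|_{-W},$$
where the norm of $u$ is taken over $B\cap\Omega$. Apply Lemma 5 to $\tilde v$. The conditions in part (b) are linear conditions on $v$.

It remains to convert the norms. If $r=\ell(z)$, then $|\Phi-\Phi(z')-W|\le1$ by (4), and Lemma 5(a) gives (6).

If $r<\ell(z)$, then $|\Phi-\Phi(z')-W|\le CA^2$. Lemma 5(b) gives $u$ with $\mathcal B(v,u)=\|v\|_+^2$ and
$$\|u\|_{-,O}\le Ce^{CA^2}\frac{\sqrt\kappa\,r}K\|v\|_+\le C\frac{Ae^{CA^2}}K\frac r{\ell(z)}\|v\|_+.$$
Choose $K\ge Ae^{CA^2}$. ∎

### 2.4 The global estimate

**Lemma 7.** If $A$ is large enough, there is a closed subspace $V\subset H^1_0(\Omega)$ with
$$\operatorname{codim}V\le C_*n^2\lambda^{d-2}\log\lambda$$
such that
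$$\|v\|_+\le C\sup_{0\ne u\in X}\frac{\mathcal B(v,u)}{\|u\|_-}\qquad(v\in V).\tag{8}$$

*Proof.* Choose a maximal disjoint family of balls $B(z_j,r_j/10)$, with $z_j\in\overline\Omega$ and $r_j=r(z_j)$. Since $r$ is $\frac1{10}$-Lipschitz, the balls $B(z_j,r_j/2)$ cover $\overline\Omega$. The balls $B_j=B(z_j,r_j)$ have bounded overlap, and intersecting ones have comparable radii. Take a subordinate partition of unity $\chi_j$ on $\overline\Omega$ with $|\nabla\chi_j|\le C/r_j$. Define
$$V=\{v\in H_0^1(\Omega):\chi_jv\in V_{z_j}\text{ for all }j\}.$$

Only balls with $r_j<\ell(z_j)$ impose conditions, and these satisfy $D(z_j)\le10r_j$. In a fixed bounded region, the $Cs$-neighbourhood of the skeleton has volume at most $C_*n^2s^2$. So at most $C_*n^2s^{2-d}$ of these balls have $r_j\in[s,2s]$. Each imposes at most $C_*(\lambda s)^{d-2}$ conditions. Since $c_*/\lambda\le r_j\le1$, summing over dyadic $s$ proves the codimension bound.

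Let $v\in V$. Let $u_j$ correspond to $\chi_jv$ in Lemma 6, and put $u=\sum_j\chi_ju_j\in X$. We have $r_j\tau\ge c$ on $B_j$, so multiplication by $\chi_j$ is uniformly bounded in both norms. Thus $\|u\|_-\le C\|v\|_+$. By (5) and (6),
$$\mathcal B(v,u)\ge\sum_j\|\chi_jv\|_+^2-C\sum_j\frac{\ell(z_j)}{Ar_j}\cdot\frac{r_j}{\ell(z_j)}\|v\|_{+,B_j}^2\ge\Big(c-\frac CA\Big)\|v\|_+^2.$$
This proves (8) for large $A$. ∎

## 3. Proof of Proposition 4

Write $[u]_E^2=\int_Ee^{-2\Phi}\kappa\tau^{-2}|\nabla u|^2$.

**Approximate solutions.** Fix $z\in G$, freeze $\tau,\kappa,\ell$ at $z$, and use the coordinates at $z$. Suppose that the cube $Z=(-\ell,\ell)^d$ lies in $G$. Let $Z^0=(-\ell/2,\ell/2)^d$. Consider the real harmonic functions
$$H=\sum_{\xi\in\Xi}c_\xi e^{|\xi|t+i\xi\cdot x'},\qquad c_{-\xi}=\overline{c_\xi},$$
where
$$\Xi=\{\xi\in(2\pi/\ell)\mathbb Z^{d-1}:\ \big||\xi|-\tau\big|\le\sqrt\kappa\}.$$
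The width of this shell is $A/\pi$ times the lattice spacing. For large $A$, the functions $H$ therefore form a space of dimension at least $c(\tau\ell)^{d-2}\ge c_*\lambda^{(d-2)/2}$.

The modes are orthogonal in $x'$ on both $Z$ and $Z^0$. For $\xi\in\Xi$, the substitution $s=\sqrt\kappa\,t$ gives
$$\int_{\mathbb R}e^{2(|\xi|-\tau)t-\kappa t^2}dt\le C\int_{|t|<\ell/2}e^{2(|\xi|-\tau)t-\kappa t^2}dt.$$
Together with (4) and $|\xi|\ge\tau/2$, this shows
$$\|H\|_{-,Z}\le C[H]_{Z^0}.$$

Take $\chi\in C_c^\infty(Z)$ with $0\le\chi\le1$, $\chi=1$ on $Z^0$, and $|\nabla\chi|\le C/\ell$. Since $\sigma$ is constant on $Z$, we have $\mathcal B(\chi v,H)=0$ for $v\in H^1_0(\Omega)$. Hence (5) gives
$$|\mathcal B(v,\chi H)|\le\frac CA\|v\|_{+,Z}[H]_{Z^0}.$$

By hypothesis $\lambda\rho^2$ is large, so $G$ contains at least $c_*\rho^d\lambda^{d/2}$ disjoint cubes $Z_k$ of this kind. Let $E=\bigcup_kZ_k^0$, and let $\mathcal U$ be the space of sums $U=\sum_k\chi_kH_k$. Then
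$$\dim\mathcal U\ge c_*\rho^d\lambda^{d-1},\qquad\|U\|_-\le C[U]_E,\qquad|\mathcal B(v,U)|\le\frac CA\|v\|_+[U]_E.\tag{9}$$

**Correction.** By (8) and Hilbert space duality, the map $u\mapsto\mathcal B(\cdot,u)$ from $(X,\|\cdot\|_-)$ to the dual of $(V,\|\cdot\|_+)$ has a linear right inverse of norm at most $C$. So there is a linear map $\mathcal R:\mathcal U\to X$ with
$$\mathcal B(v,U-\mathcal RU)=0\quad(v\in V),\qquad\|\mathcal RU\|_-\le\frac CA[U]_E.$$
Now fix $A$ large enough for the preceding steps, and so that the last bound is at most $\frac12[U]_E$.

**Counting.** The functional $\mathcal B(\cdot,U-\mathcal RU)$ on $H^1_0(\Omega)$ depends linearly on $U$ and lies in the annihilator of $V$. That annihilator has dimension at most $C_*n^2\lambda^{d-2}\log\lambda$. By the hypothesis on $\lambda$, this is less than $\dim\mathcal U$.

Thus for some $U\ne0$ the function $u=U-\mathcal RU\in X$ is an exact solution. It satisfies
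$$[u]_G\ge\tfrac12[U]_E>0,\qquad\|u\|_-\le C[U]_E\le C[u]_G.$$
Since $\tau\ge1$ and $c_*/\lambda\le\kappa/\tau^2\le C_*/\lambda$, this proves (3). ∎

## 4. Proof of Theorem 3

From now on constants may depend on $\Omega,\Sigma,a,b$.

**A reference function.** There is $\psi\in C_c^\infty(\mathbb R^d)$ with
$$\nabla\psi\ne0\text{ on }\overline\Omega,\qquad\nu_F\cdot\nabla\psi<0\text{ on }\overline{F\setminus\Sigma_0}\text{ for each boundary facet }F.\tag{10}$$

To construct it, note that boundary facets with opposite outer normals are disjoint, because $\Omega$ is Lipschitz. Let $\phi\ge0$ be a mollifier with small support and $\phi(0)>0$. Put $\psi_0=1_\Omega*\phi$. For $x\in F$,
$$\nu_F\cdot\nabla\psi_0(x)=-\int_{\partial\Omega}\phi(x-y)\,\nu_F\cdot\nu(y)\,dS(y)<0.$$
After adding a small generic linear function, $\psi_0$ has finitely many critical points in $\overline\Omega$, all interior.

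Take a small ball $B_0$ about the centre of $\Sigma_0$ on which $\nabla\psi_0\ne0$. The open set $\Omega\cup B_0$ is connected and $d\ge2$. So some diffeomorphism $\Theta$, compactly supported in this set, moves all those critical points into $B_0\setminus\overline\Omega$. Then $\psi_0\circ\Theta^{-1}$ satisfies (10).

The conditions (10) are open in $C^1$. We may therefore take $\psi$ to be a polynomial with rational coefficients near $\overline\Omega$, cut off farther away. For each cell put $m_Q=\max_{\overline Q}\psi$.

Neighbouring cells can have equal values of $m_Q$. The next lemma breaks such ties in favour of any given cell.

**Lemma 8.** There are $M,c>0$ such that, for all large $n$ and every cell $P$, there exist an $M$-admissible $\psi_P$ and a cube $G\subset P$ of side $ch^2$ with
$$\psi_P\ge m_P+h^2\text{ on }G,\qquad\psi_P\le m_Q\text{ on every cell }Q\ne P.$$

*Proof.* Let $M_2=\sup|D^2\psi|$, $C_1=d(1+M_2)$ and $J=4(C_1+2)$. Let $y$ maximize $\psi$ on $\overline P$.

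One of the $d+1$ intervals $(J^kh,J^{k+1}h]$, $0\le k\le d$, contains none of the numbers $|\partial_i\psi(y)|$. Put $s=J^k$ for this $k$. Each index $i$ is then either *flat*, meaning $|\partial_i\psi(y)|\le sh$, or *steep*, meaning $|\partial_i\psi(y)|>Jsh$. For steep $i$, the coordinate $y_i$ is the endpoint of the $i$th side of $P$ in the direction of increasing $\psi$.

Obtain $y'\in\overline P$ from $y$ by replacing its flat coordinates with those of the centre of $P$. By Taylor's formula, $\psi(y')\ge m_P-C_1sh^2$. Fix $\zeta\in C_c^\infty((-\frac14,\frac14)^d)$ with $0\le\zeta\le1=\zeta(0)$, and put
$$\psi_P(x)=\psi(x)+(C_1+2)sh^2\,\zeta\big((x-y')/h\big).$$
The added term is $O(h)$ in $C^1$ and $O(1)$ in $C^2$. By (10), $\psi_P$ is $M$-admissible for a fixed $M$ and all large $n$. Since $\psi_P(y')\ge m_P+2h^2$ and $|\nabla\psi_P|\le M$, the cube $G$ exists.

Now let $x\in Q\ne P$ lie in the support of the added term. Then $Q$ lies beyond the hyperplane $x_i=y_i$ for some steep $i$. We can move $x$ a further distance $h/2$ in that direction without leaving $Q$. Along this segment $\psi$ increases at a rate of at least $Jsh-M_2\sqrt d\,h\ge Jsh/2$. Hence
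$$m_Q\ge\psi(x)+Jsh^2/4\ge\psi_P(x).$$
At all other points of $Q$ we have $\psi_P=\psi\le m_Q$. ∎

**The weights.** Take $\beta$ from Proposition 4, and an integer $\lambda\asymp n^{2d+2}\log n\asymp T$ satisfying its hypothesis with $\rho=ch^2$. Choose any weights with
$$\tfrac14\exp(-2\lambda e^{\beta m_Q})\le w_Q\le\exp(-2\lambda e^{\beta m_Q}).\tag{11}$$
They depend on neither $\sigma$ nor $P$, and they lie in $[e^{-CT},1]$.

Apply Proposition 4 with $\Phi=\lambda e^{\beta\psi_P}$ and the cube $G$. By Lemma 8,
$$w_Q\le e^{-2\Phi}\text{ on }Q\ne P,\qquad e^{-2\Phi}\le4w_Pe^{-c\lambda h^2}\text{ on }G.$$
Also $e^{-2\Phi}\ge e^{-C\lambda}$ everywhere. So (3) gives
$$\sum_{Q\ne P}w_QE_Q(u)+e^{-C\lambda}\|u\|_{H^1}^2\le Ce^{-c\lambda h^2}w_PE_P(u).$$
For large $n$ we have $Ce^{-c\lambda h^2}\le1/(2N)$. Since $u\ne0$, we can normalize so that $w_PE_P(u)=1$. This proves (2). ∎

## 5. Proof of Theorem 1

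**Upper bound.** Let $\sigma,\sigma'\in\mathcal C_n$, and put $\eta_Q=(\sigma_Q-\sigma'_Q)/w_Q$. After exchanging $\sigma$ and $\sigma'$ if necessary, some cell $P$ has $\eta_P=\|\eta\|_\infty$. Take the solution $u$ given by Theorem 3 for $\sigma$ and $P$. By (1),
$$(\Lambda_\sigma-\Lambda_{\sigma'})(u,u)\ge\int_\Omega(\sigma-\sigma')|\nabla u|^2=\sum_Q\eta_Qw_QE_Q(u)\ge\tfrac12\|\eta\|_\infty.$$
Since $w_Q\le1$,
$$\|\sigma-\sigma'\|_\infty\le\|\eta\|_\infty\le2e^{2CT}\|\Lambda_\sigma-\Lambda_{\sigma'}\|.$$

**Lower bound.** The derivative of $\Lambda$ at the constant $(a+b)/2$ in a direction $q$ is the form $\int q\nabla u\cdot\nabla v$, evaluated on harmonic extensions. For such extensions of unit vectors of $X$, interior estimates give
$$|\partial_1^k(\nabla u\cdot\nabla v)|\le C^{k+1}k!$$
on a fixed ball compactly contained in $\Omega$.

Let $P$ be a cell near the centre of this ball. Put $k=\lfloor cn\rfloor$ with $c$ small, and
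$$q=\sum_{j=0}^k(-1)^j\binom kj1_{P+jhe_1}.$$
Then $\int q\nabla u\cdot\nabla v$ is the integral over $P$ of a $k$th finite difference of step $h$. Its modulus is at most $C(Ckh)^k\le Ce^{-k}$. Since $\|q\|_\infty\ge1$, we get $L_N\ge e^k/C$. ∎

**Remark.** The upper bound also holds with full data on any bounded Lipschitz domain $\Omega_0$, for conductivities that are constant on the cells contained in $\Omega_0$ and equal to a fixed constant elsewhere. Apply Theorem 3 in a cube containing $\Omega_0$, restrict $u$ to $\Omega_0$, and repeat the argument. This covers Rondi's geometry of a subdivided cube inside a ball.

## 6. Proof of Theorem 2

Choose a small closed cube $\Gamma$ of a fixed rational grid that meets $\overline\Omega$ exactly in one facet $S\subset\Sigma$, lying inside a flat part of the boundary. Let $\Omega'$ be the interior of $\overline\Omega\cup\Gamma$, and let $\Sigma'$ be the open facet of $\Gamma$ opposite to $S$.

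Since $\mathcal C_n\subset\mathcal C_{jn}$, we may replace $n$ by a fixed multiple. So we may assume that $\Gamma$ is a union of cells and that $n$ is large. Extend $\hat\sigma$ by $a$, and apply Theorem 3 to $(\Omega',\Sigma')$ after a fixed dilation. We use the resulting weights for the cells in $\Omega$. The resulting solutions, restricted to $\Omega$, satisfy (2) and vanish on $\partial\Omega\setminus S$.

### 6.1 A space of polynomial dimension

Subdivide each grid interval at the points of distance $2^{-j}h$ from its endpoints, $1\le j\le p$. We call the two outermost subintervals *end intervals*. Products of subintervals are called *boxes*.

Let $V_p\subset X$ consist of the continuous functions that vanish on $\partial\Omega\setminus S$ and are polynomials of degree at most $p$ in each variable on each box. Then $\dim V_p\le CNp^{2d}$.

**Lemma 9.** Let $u$ be a solution in $\Omega'$ that vanishes on $\partial\Omega'\setminus\Sigma'$. Then some $v\in V_p$ satisfies
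$$\|\nabla(u-v)\|_{L^2(\Omega)}\le Cn^Ce^{-cp}\|u\|_{H^1(\Omega')}.$$

*Proof.* Rescale the cells to unit size and extend $u$ by zero. We use the local boundedness and Hölder estimates for uniformly elliptic divergence-form equations with bounded coefficients. These hold up to a zero Dirichlet boundary satisfying a uniform exterior cone condition [8, Chapter 8]. After dividing by $Cn^C\|u\|_{H^1}$, we may assume that $u$ has $C^\gamma$ norm at most $1$ in the unit neighbourhood of $\Omega$. Here $\gamma\in(0,1)$ is fixed.

*Derivative bounds.* Let $s_i=\operatorname{dist}(x_i,\mathbb Z)$. Within $B(x,s_i)$, the coefficient and the domain do not depend on the $i$th coordinate. By difference quotients, all $\partial_i^ku$ are solutions there, with the same zero boundary condition.

For such solutions, Caccioppoli's inequality and local boundedness show that one application of $\partial_i$ costs a factor $C/\theta$ in the supremum norm when the radius is reduced by $\theta$. If the ball lies in $\Omega'$, first subtract $u(x)$. Otherwise $|u|\le Cs_i^\gamma$ on the ball already. Taking $k$ steps with $\theta=s_i/(2k)$ gives
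$$|\partial_i^ku(x)|\le(Ck)^ks_i^{\gamma-k}\qquad(k\ge1).\tag{12}$$

Let $s_*$ be the second smallest of $s_1,\dots,s_d$. Then
$$|\nabla u|\le Cs_*^{\gamma-1}.\tag{13}$$
If $s_i\ge s_*$, the bound on $\partial_iu$ follows from (12). If $s_i<s_*$, harmonicity in the cell gives $\partial_i^2u=-\sum_{j\ne i}\partial_j^2u=O(s_*^{\gamma-2})$. We then integrate in $x_i$ from the point where $s_i=s_*$.

*Interpolation.* Let $I_i$ be piecewise Chebyshev–Lobatto interpolation of degree $p$ in $x_i$. Its operator norm for the supremum norm is at most $Cp$. Put $v=I_1\cdots I_du\in V_p$.

We have $|u-I_iu|\le Ce^{-cp}$. On end intervals this follows from Hölder continuity. On the other intervals it follows from (12) and geometric convergence of interpolation for analytic functions, which also gives $|\partial_i(u-I_iu)|\le Ce^{-cp}/s_i$.

Telescoping yields $|u-v|\le Ce^{-cp}$, with a smaller $c$. Markov's inequality, applied to $I_iu-v$, then gives
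$$|\partial_i(u-v)|\le Cp^2e^{-cp}/s_i\qquad\text{where }s_i>2^{-p}.\tag{14}$$

For a bound valid everywhere, consider a box whose $i$th side has length $l$. Let $o$ be the largest oscillation of $u$ on a segment in the box parallel to $e_i$. Markov's inequality gives $|\partial_iv|\le Cp^Co/l$. There are two cases.

- If at most one side of the box is an end interval, then $s_*$ varies by at most a factor $2$ on the box. So (13) gives $o/l\le Cs_*^{\gamma-1}$.
- Otherwise $s_*\le2^{-p}\le l$ on the box. So $o/l\le l^{\gamma-1}\le s_*^{\gamma-1}$.

Thus
$$|\nabla(u-v)|\le Cp^Cs_*^{\gamma-1}.\tag{15}$$

In a cell, the set $\{s_*<s\}$ has measure $O(s^2)$. Hence $s_*^{\gamma-1}\in L^q$ for some $q>2$. Choose $c'>0$ small. Use (14) where $s_i>e^{-c'p}$, and use (15) with Hölder's inequality on the rest of the cell. The $L^2$ error is at most $Ce^{-cp}$ per cell. Summing and rescaling proves the lemma. ∎

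### 6.2 The semidefinite program

Suppose the data give a symmetric form $Y$ on $V_p$ with
$$|Y(v,v)-\Lambda_{\hat\sigma}(v,v)|\le\delta\|\nabla v\|_{L^2}^2,\qquad0<\delta\le\tfrac12.\tag{16}$$
Following Harrach [11], consider
$$\text{minimize }\sum_Q\frac{\sigma_Q}{w_Q}\quad\text{subject to}\quad\sigma\in[a,b+1]^N,\quad\mathcal B_\sigma-Y\succeq0\text{ on }V_p.\tag{17}$$
The last constraint is a linear matrix inequality in $\sigma$. By (1) and (16), $\hat\sigma+\delta$ is feasible, and so is every point of $[b+\frac12,b+1]^N$.

**Error bound.** Let $\sigma$ be feasible, with objective value within $\delta$ of the minimum. Put
$$\eta_Q=(\sigma_Q-\hat\sigma_Q)/w_Q,\qquad\delta'=e^{CT}(\delta+e^{-cp}),$$
with $C$ large. Comparison with $\hat\sigma+\delta$ gives $\sum_Q\eta_Q\le\delta'$.

Fix a cell $P$. Let $u$ be the corresponding solution for $\hat\sigma$, and let $v$ be its approximation from Lemma 9. Feasibility gives
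$$\mathcal B_\sigma(v,v)\ge\Lambda_{\hat\sigma}(v,v)-\delta\|\nabla v\|_{L^2}^2.$$
Both forms are bounded by $b+1$ with respect to $\|\nabla\cdot\|_{L^2}$. Replacing $v$ by $u$, and using $\Lambda_{\hat\sigma}(u,u)=\mathcal B_{\hat\sigma}(u,u)$, we obtain $\int(\sigma-\hat\sigma)|\nabla u|^2\ge-\delta'$. By (2),
$$\eta_P\ge-\delta'-\frac{\|\eta\|_\infty}{2N}\qquad\text{for every }P.$$
Combined with $\sum_Q\eta_Q\le\delta'$, these inequalities also give $\eta_P\le N\delta'+\frac12\|\eta\|_\infty$. Hence
$$\|\sigma-\hat\sigma\|_\infty\le\|\eta\|_\infty\le2N\delta'.$$
Take an integer $p\asymp T+\log(1/\varepsilon)$ with a large enough implied constant, and put $\delta=2^{-p}$. Then $2N\delta'+\delta\le\varepsilon$.

**Complexity.** Below, "polynomial" refers to $N+\log(1/\varepsilon)$.

The weights in (11) can be chosen as powers of two in polynomial time. It suffices to compute each $m_Q$ to accuracy $c/\lambda$, by evaluating the fixed polynomial $\psi$ on a grid of polynomial size.

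The space $V_p$ has a basis of tensor products of hat functions and polynomial bubbles with rational coefficients. In this basis the matrices of the forms $E_Q$ are rational and computable in polynomial time. Their sum is positive definite and has polynomial bit size, so its least eigenvalue is at least $2^{-\mathrm{poly}}$. Use the nonzero traces of the basis functions as voltages. Then (16) holds once the measurements are known to polynomially many bits.

Finally we use the ellipsoid method [9]. Suppose a convex set has known inscribed and circumscribed balls and a polynomial-time separation routine. Given a rational linear objective, the method returns a point within $\delta$ of a feasible $\delta$-optimal point. Its running time is polynomial in the input size and $\log(1/\delta)$.

For (17), the two balls are supplied by the cubes $[b+\frac12,b+1]^N$ and $[a,b+1]^N$. Symmetric Gaussian elimination either certifies the matrix inequality or produces a violated linear inequality. The output therefore has error at most $2N\delta'+\delta\le\varepsilon$. ∎
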